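# Global stability of the Lamb–Oseen vortex for the fluid+disk system and long-time motion of the disk

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a rigid disk moving freely in a planar viscous incompressible fluid. We prove that the Lamb–Oseen vortex attracts all its finite-energy perturbations, whatever the circulation and the size of the perturbation, and we obtain the optimal rate for perturbations in $L^2\cap L^q$, $1<q<2$. The same result holds outside a fixed obstacle. For localized perturbations we also compute the next term of the flow and the asymptotic trajectory of the disk. The main new tool is a uniform bound on the energy of the perturbation.

## 1. Introduction

We study a rigid solid $\mathcal S(t)$ immersed in a viscous incompressible fluid that occupies $\mathcal F(t)=\mathbb R^2\setminus\mathcal S(t)$. With viscosity and fluid density equal to $1$, the equations read
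$$
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\qquad \operatorname{div}u=0\qquad\text{in }\mathcal F(t),\tag{1.1}
$$
$$
u=\ell+\omega\,(x-h)^\perp\quad\text{on }\partial\mathcal S(t),\qquad \ell=h',\tag{1.2}
$$
$$
m\ell'=-\int_{\partial\mathcal S(t)}\Sigma(u,p)n,\qquad \mathcal J\omega'=-\int_{\partial\mathcal S(t)}(x-h)^\perp\cdot\Sigma(u,p)n.\tag{1.3}
$$
Here $\Sigma(u,p)=-p\,\mathrm{Id}+2D(u)$, $D(u)$ is the symmetric gradient, and $n$ points out of the fluid. The solid has center of mass $h$, angular velocity $\omega$, mass $m$ and inertia $\mathcal J$.

Our main concern is *the disk*, that is, a homogeneous disk of radius $1$. We also treat a *free body* of arbitrary shape, and an *obstacle*, for which $h=\ell=0$, $\omega=0$ and (1.3) is dropped. The solid is always smooth and compact, with connected complement. By scaling we assume $\mathcal S(t)\subset\overline B(h(t),1)$. We extend $u$ to $\mathcal S(t)$ by the rigid velocity, and write $\|\cdot\|_p$ for the norm of $L^p(\mathbb R^2)$ and $\|\cdot\|=\|\cdot\|_2$.

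The Lamb–Oseen vortex and its vorticity are
$$
\Theta(t,x)=\frac{x^\perp}{2\pi|x|^2}\Big(1-e^{-|x|^2/4t}\Big),\qquad G(t,x)=\frac1{4\pi t}e^{-|x|^2/4t}.
$$
We start at $t=1$ with $h(1)=0$. This loses no generality, since a time shift changes $\Theta$ only by $O(t^{1/p-3/2})$ in $L^p$. Given $\alpha\in\mathbb R$, we set
$$
v=u-\alpha\Theta,\qquad v_0=v(1).
$$
Initial data are *admissible* if $u(1)$ is divergence-free on $\mathbb R^2$, rigid on $\mathcal S(1)$ (zero for an obstacle), and $v_0\in L^2$. By a *solution* we mean one such that:

- $v\in C([1,\infty);L^2)\cap C((1,\infty);H^1)$ and $\ell,\omega\in H^1_{loc}(1,\infty)$;
- $\partial_tv,\nabla^2v,\nabla p$ are square integrable over the fluid region on compact subintervals of $(1,\infty)$.

All admissible data generate a solution for the disk [FH, Theorem 1.2 and Section 3] and for an obstacle [GM1].

For the disk with $\alpha=0$, the Cauchy theory is due to Takahashi and Tucsnak [TT]. Ervedoza, Hillairet and Lacave [EHL] proved decay estimates for small data in $L^2\cap L^q$, and Ferriere and Hillairet [FH] removed this smallness. For $\alpha\neq0$, [FH, Theorem 1.3] gives $t^{1/2-1/p}\|v(t)\|_p\to0$ for $2<p<\infty$ and $\ell=O(t^{-1/q})$, with the vortex centered at the disk. That theorem has four assumptions: $\alpha$ is small, the perturbation is small in $L^2$, it belongs to $L^q$ for some $q<2$, and the initial vortex is sufficiently spread out.

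Outside an obstacle, convergence to the vortex was proved by Iftimie, Karch and Lacave [IKL] for small data. Gallay and Maekawa [GM1] allowed large perturbations in $L^2\cap L^q$, and Maekawa [M] large perturbations in $L^2$. To our knowledge, all such results require $\alpha$ to be small. Large circulations were handled by Gallay and Wayne [GW] in the whole plane, for integrable vorticity. No uniform $L^1$ bound on the vorticity was available in the presence of a solid.

Our first result removes all four assumptions. Set
$$
\mathcal D(t)=\|v(t)\|+t^{1/2}\big(\|v(t)\|_\infty+\|\nabla v(t)\|+|\ell(t)|+|\omega(t)|\big)+t^{-1/2}|h(t)|.
$$

**Theorem 1.1.** *Consider the disk or an obstacle. For every $\alpha\in\mathbb R$ and all admissible data,*
$$\lim_{t\to\infty}\mathcal D(t)=0.$$
*If moreover $v_0\in L^q$ for some $q\in(1,2)$, then $\mathcal D(t)=O(t^{1/2-1/q})$. In particular,*
$$
\|u(t)-\alpha\Theta(t)\|_p=O(t^{1/p-1/q})\quad(2\le p\le\infty),\qquad |\ell(t)|=O(t^{-1/q}).
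$$
*The same statements hold with $\Theta(t,x-h(t))$ in place of $\Theta(t,x)$.*

The core of the proof is convergence in the energy norm, which does not depend on the shape of the solid.

**Theorem 1.2.** *Consider any solution for a free body or an obstacle, with any $\alpha\in\mathbb R$. Then $\|v(t)\|\to0$. Moreover, for $0<\mu<1/2$,*
$$
\|v(t)\|=O(t^{-\mu})\quad\Longleftrightarrow\quad\|e^{t\Delta}v_0\|=O(t^{-\mu}).
$$

This is an analogue of Wiegner's theorem [W]. It shows that the exponent in Theorem 1.1 is optimal for every $\alpha$. Indeed, if $v_0$ is smooth outside the solid and equals $|x|^{-1-b}x^\perp$ for large $|x|$, with $2/q<b<2$, then $v_0\in L^q$ and $\|e^{t\Delta}v_0\|$ is of exact order $t^{(1-b)/2}$. For a non-circular free body, Theorem 1.2 is an *a priori* statement. We do not construct solutions in that case, and we do not prove pointwise bounds on $\ell$.

The extraction of a leading term for the nonlinear system with $\alpha=0$ was left open in [FH]. Our last result provides it for every $\alpha$. Let $\mathbb P_0$ be the Leray projector of the plane. For $P\in\mathbb R^2$, define the dipole
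$$E_P(t)=\mathbb P_0(G(t)P)=-P^\perp\cdot\nabla\Theta(t).$$

**Theorem 1.3.** *Consider the disk, with any $\alpha\in\mathbb R$. Assume that $(1+|x|)^\beta(v_0-E_{P_0}(1))\in L^1$ for some $P_0\in\mathbb R^2$ and $\beta\in(0,1]$. Let $P=P_0+(m-\pi)\ell(1)$ and $0<\gamma<\min(\beta/2,1/4)$. Then*
$$
\|u(t)-\alpha\Theta(t)-E_P(t)\|_p=O(t^{1/p-1-\gamma})\quad(2\le p\le\infty),\qquad \omega(t)=\frac{\alpha}{8\pi t}+O(t^{-1-\gamma}).
$$
*Furthermore, there is $h_\infty\in\mathbb R^2$ such that*
$$
h(t)=\begin{cases}\dfrac{P}{8\pi}\log t+h_\infty+O(t^{-\gamma})&\text{if }\alpha=0,\\[2mm] \dfrac{P^\perp}{\alpha}+\operatorname{Rot}\Big(\dfrac{\alpha\log t}{8\pi}\Big)h_\infty+O(t^{-\gamma})&\text{if }\alpha\ne0,\end{cases}
$$
*where $\operatorname{Rot}(\vartheta)$ is the rotation of angle $\vartheta$.*

The hypothesis covers all admissible data with compactly supported vorticity. Without circulation, the disk escapes to infinity whenever $P\ne0$; this drift was found for the linearized system in [EHL]. With nonzero circulation, the disk stays bounded and approaches a circle, possibly reduced to a point.

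Our starting point is the logarithmic energy estimate of [GM1, FH], which gives $\|v(t)\|^2\lesssim\log t$. The vortex supplies a bounded amount of energy per unit of $\log t$. We observe that a perturbation of large energy $M$ cannot concentrate at frequencies much lower than $(t\sqrt M)^{-1/2}$, so that it dissipates far more than this supply. This frequency splitting, in the spirit of Schonbek [S], gives a uniform bound on $\|v(t)\|$. We then rescale the solution, as in [IKL]. The solid disappears in the limit, and the whole-plane results of [GW] identify the limit. The truncations of stream functions used below are borrowed from the literature on small bodies [ILN, LT, FRZ].

Section 2 contains the energy estimates, an approximate Duhamel formula and two uniqueness lemmas. Theorem 1.2 is proved in Section 3, and Theorems 1.1 and 1.3 in Section 4. The uniqueness lemmas are proved in the appendix.

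## 2. Preliminary constructions and technical lemmas

Constants may depend on $\alpha$, on the solid and on the solution, but never on time.

### 2.1. Notation and correctors

We have $\partial_t\Theta=\Delta\Theta$ and $\Theta\cdot\nabla\Theta=-\nabla\Pi$ for a radial function $\Pi$. We also have
$$
|\nabla^j\Theta(t,x)|\le C_j(\sqrt t+|x|)^{-1-j},\qquad \|\Theta(t)-\Theta(s)\|^2\le C|\log(t/s)|.
$$
The operator $\mathcal N(t)=e^{t\Delta}\mathbb P_0\operatorname{div}$ satisfies
$$
\|\mathcal N(t)F\|_b\le Ct^{-\frac12-\frac1a+\frac1b}\|F\|_a\qquad(1\le a\le b\le\infty).\tag{2.1}
$$
We set
$$
F[z]=z\otimes z+\alpha(\Theta\otimes z+z\otimes\Theta),\qquad \mathcal Kz(t)=-\alpha\int_0^t\mathcal N(t-s)(\Theta\otimes z+z\otimes\Theta)(s)\,ds .
$$

Let $\phi(t,x)$ be divergence-free, and let $\psi$ be its stream function vanishing at $h(t)$. For $\eta\in C_c^\infty(B(0,R))$ equal to $1$ on $B(0,3/2)$, define
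$$k_\eta[\phi]=\nabla^\perp\big(\eta(\cdot-h)\psi\big).$$
Then $\phi-k_\eta[\phi]$ is divergence-free and vanishes near $\mathcal S(t)$. With the norms of $\phi$ taken on $B(h,R)$, direct differentiation gives
$$
\|k_\eta[\phi]\|_{W^{j,\infty}}\le C_{\eta,j}\|\phi\|_{W^{j,\infty}},\qquad \|\partial_tk_\eta[\phi]\|_\infty\le C_\eta\big(\|\partial_t\phi\|_\infty+|\ell|\,\|\phi\|_\infty\big).\tag{2.2}
$$
We fix one such cut-off $\chi$ with $R=2$, and write $B=B(h(t),2)$ and $c[\phi]=k_\chi[\phi-\phi(t,h)]$. Then $\phi-c[\phi]$ equals the constant $\phi(t,h)$ near $\mathcal S(t)$, and
$$
\|c[\phi]\|_{W^{1,\infty}}\le C\|\nabla\phi\|_\infty,\qquad\|\partial_tc[\phi]\|_\infty\le C\big(\|\nabla\partial_t\phi\|_\infty+|\ell|\,\|\nabla\phi\|_\infty\big).\tag{2.3}
$$

### 2.2. Energy estimates

Given $\tau\ge0$, put $\sigma=t+\tau$ and
$$
c=\alpha\,c[\Theta(\sigma)],\qquad U=\alpha\Theta(\sigma)-c,\qquad w=w^\tau=u-U.
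$$
The field $w$ is rigid on $\mathcal S(t)$, with velocities $\ell_w=\ell-\alpha\Theta(\sigma,h)$ and $\omega$. For an obstacle it vanishes there, because $\Theta(\sigma,0)=0$. The energy
$$\mathcal E=\int_{\mathcal F(t)}|w|^2+m|\ell_w|^2+\mathcal J\omega^2$$
is equivalent to $\|w\|^2$. By (2.3), $\|c\|_{W^{1,\infty}}\le C/\sigma$, so that $\|w^0-v\|_{H^1}\le C/t$.

**Lemma 2.1.** *With $C$ independent of $\tau$,*
$$
\frac{d\mathcal E}{dt}+\|\nabla w\|^2\le C\int_{\mathbb R^2}\frac{|w|^2}{\sigma+|x|^2}\,dx+\frac C{\sigma^2}\big(1+\|w\|^2\big).\tag{2.4}
$$

*Proof.* Evaluate $\Theta$ and $\Pi$ at time $\sigma$. In $\mathcal F(t)$ we have
$$
(\partial_t+u\cdot\nabla-\Delta)w+\nabla p=-\alpha\,w\cdot\nabla\Theta+\alpha^2\nabla\Pi-\Delta c+r,\tag{2.5}
$$
where $r=\partial_tc+u\cdot\nabla c+\alpha\,c\cdot\nabla\Theta$ is supported in $B$. Let $b=\|w\|_{L^2(B)}$, so that $|\ell_w|\le Cb$. By (2.3),
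$$\|r\|\le C\sigma^{-1}(\sigma^{-1/2}+b).$$
The same bound holds for the derivative of $\ell_U=\alpha\Theta(\sigma,h)$.

Multiply (2.5) by $w$ and integrate over $\mathcal F(t)$. Since $D(U)=0$ near the solid, we have $\Sigma(u,p)=\Sigma(w,p)$ on its boundary. Using (1.3) and the identity $2\int_{\mathcal F}|D(w)|^2=\|\nabla w\|^2$, we get
$$
\frac12\frac{d\mathcal E}{dt}+\|\nabla w\|^2=\int_{\mathcal F(t)}\big(-\alpha\,w\cdot\nabla\Theta+\alpha^2\nabla\Pi-\Delta c+r\big)\cdot w-m\,\ell_U'\cdot\ell_w .
$$
On $\mathcal S(t)$, both $\nabla\Pi$ and $\Delta c=\alpha\Delta\Theta$ are $O(\sigma^{-3/2})$. Over the whole plane, $\int\nabla\Pi\cdot w=0$ and $|\int\Delta c\cdot w|\le C\sigma^{-1}\|\nabla w\|$. Hence the right-hand side is at most
$$
C\int\frac{|w|^2}{\sigma+|x|^2}+\frac C\sigma\big(\|\nabla w\|+\sigma^{-1}+b^2\big).
$$
Finally $b^2\le C\|w\|_4^2\le C\|w\|\|\nabla w\|$, and Young's inequality concludes. ∎

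**Corollary 2.2.** *For $1\le s\le t$,*
$$
\|v(t)\|^2+\int_s^t\|\nabla v\|^2\le C\big(\|v(s)\|^2+1+\log(t/s)\big).\tag{2.6}
$$
*If $t\le2s$, then*
$$
\|v(t)\|^2+\int_s^t\|\nabla v\|^2\le C\big(\|v(s)\|^2+s^{-1}\big).\tag{2.7}
$$

*Proof.* Gronwall's lemma with $\tau=0$ gives (2.7). For (2.6) we shift the vortex, as in [GM1], taking $\tau=t$. Then $\sigma\in[t,2t]$ on $[s,t]$, so Gronwall's lemma gives
$$\|w^\tau(t)\|^2+\int_s^t\|\nabla w^\tau\|^2\le C\big(\|w^\tau(s)\|^2+1\big).$$
It remains to note that, for $s\le s'\le t$,
$$\|(w^\tau-v)(s')\|^2\le C\big(1+\log(t/s')\big),\qquad \|\nabla(w^\tau-v)(s')\|^2\le C/s'.\qquad∎$$

### 2.3. A Duhamel formula in the whole plane

**Lemma 2.3.** *For $t,\theta\ge1$,*
$$
e^{\theta\Delta}v(t)=e^{(t-1+\theta)\Delta}v_0-\int_1^t\mathcal N(t-s+\theta)F[v](s)\,ds+\mathcal R(t,\theta),\tag{2.8}
$$
*where, for all $\delta,\varepsilon>0$,*
$$
\|\mathcal R(t,\theta)\|\le\theta^{-1/2}\Big(\delta\int_1^t\|\nabla v\|\,ds+C_{\delta,\varepsilon}\,t^\varepsilon\Big).\tag{2.9}
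$$

*Proof.* We define $\mathcal R$ by (2.8); it is divergence-free. Let $\varphi\in C_c^\infty$ be divergence-free with $\|\varphi\|=1$. Set $d=t-s+\theta$ and $\phi(s)=e^{d\Delta}\varphi$, so that $\|\nabla^j\phi\|_\infty\le C_jd^{-(j+1)/2}$.

Take $\eta(y)=\eta_0(L^{-1}\log|y|)$ with $L\ge1$, where $\eta_0=1$ on $(-\infty,1]$ and $\eta_0=0$ on $[2,\infty)$. Then $\|\nabla^2(\eta(y)y)\|\le CL^{-1/2}$. Let $k=k_\eta[\phi]$ and split $\phi=\phi(h)+(\phi-\phi(h))$. For $L$ large, depending on $\delta$, this splitting and (2.2) give
$$
\|\nabla k\|\le\delta d^{-1/2}+C_\delta d^{-1},\qquad\|k\|_{W^{1,\infty}}\le C_\delta d^{-1/2},\qquad\|\partial_sk\|_\infty\le C_\delta(d^{-3/2}+|\ell|d^{-1/2}).
$$

Test (1.1) with $\phi-k$, which vanishes near the solid. Subtract the Navier–Stokes equations for $\alpha\Theta$ tested with $\phi$. Since $\partial_s\phi+\Delta\phi=0$, we obtain
$$
\int\mathcal R\cdot\varphi=\Big[\int u\cdot k\Big]_{s=1}^{s=t}-\int_1^t\!\!\int\big(u\cdot\partial_sk+(u\otimes u-\nabla u):\nabla k\big).\tag{2.10}
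$$
Let $b(s)$ be the $L^2$ norm of $u(s)$ on a ball of center $h(s)$ and fixed radius containing the support of $k$. Then $|\ell|\le Cb$, and $b\le C_{\delta,p}(s^{-1/2}+\|v\|_p)$ for $2\le p<\infty$. By (2.6) and the Gagliardo–Nirenberg inequality,
$$\int_1^t\|v\|_p^2\le C_pt^{2/p}(1+\log t).$$
Taking $p$ large, we deduce
$$
\sup_{[1,t]}b+\int_1^tb^2+\Big(\int_1^t\|\nabla v\|^2\Big)^{1/2}\le C_{\delta,\varepsilon}t^\varepsilon .
$$
Write $\nabla u=\nabla v+O(1/s)$. Then (2.10) is bounded by
$$
\delta\theta^{-1/2}\!\int_1^t\|\nabla v\|+C_\delta\theta^{-1/2}\Big(\sup_{[1,t]} b+\int_1^tb^2+\log t\Big)+C_\delta\int_1^t\big(d^{-3/2}b+d^{-1}\|\nabla v\|\big)ds.
$$
Since $\int_1^td^{-3/2}ds\le2\theta^{-1/2}$ and $\int_1^td^{-2}ds\le\theta^{-1}$, this gives (2.9). ∎

### 2.4. Two uniqueness lemmas

The following statements concern the whole plane and hold for every $\alpha$.

**Lemma 2.4.** *If $z\in L^\infty(0,1;L^2)\cap L^2_{loc}((0,1];H^1)$ satisfies*
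$$z(t)=-\int_0^t\mathcal N(t-s)F[z](s)\,ds,$$
*then $z=0$.*

**Lemma 2.5.** *Let $0\le\mu<3/4$, and let $z_n$ be divergence-free fields with $\|z_n(t)\|\le t^{-\mu}$ on $(0,1]$. Assume that $e^{\theta\Delta}(z_n-\mathcal Kz_n)(t)\to0$ in $L^2$ for all $\theta>0$ and $t\in(0,1]$. Then $\mathcal Kz_n(t)\to0$ in $L^2$ for all $t\in(0,1]$.*

## 3. Global stability of the Oseen vortex in the energy norm

This section proves Theorem 1.2.

### 3.1. A uniform energy bound

**Proposition 3.1.** *We have $\sup_{t\ge1}\|v(t)\|<\infty$.*

*Proof.* Fix $T\ge1$ and let $M=1+\max_{[1,T]}\|v\|^2$. Summing (2.7) over dyadic intervals gives $\int_1^t\|\nabla v\|\le C\sqrt{tM}$ for $t\le T$.

Apply Lemma 2.3 with $\theta=Kt$, where $K\ge1$, and with $\delta=1$, $\varepsilon=1/2$. In (2.1) we use
$$\|v\otimes v\|_1\le CM,\qquad \|\Theta\otimes v\|_{4/3}\le Cs^{-1/4}\sqrt M.$$
Since $\|v-e^{\theta\Delta}v\|\le\sqrt\theta\,\|\nabla v\|$, we obtain, for $1<t\le T$,
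$$
\|v(t)\|\le\|e^{t\Delta}v_0\|+C\Big(\frac MK+\sqrt{\frac MK}\Big)+\sqrt{Kt}\,\|\nabla v(t)\|.\tag{3.1}
$$

To bound $M$, we may assume that the maximum is attained at $T$. Set $L=M^{3/4}$. If $\log T\le L$, then (2.6) with $s=1$ gives $M\le CM^{3/4}$.

Otherwise, (2.6) with $s=Te^{-L}$ gives $\int_s^T\|\nabla v\|^2\le CM$. Hence there is $t\in[Te^{-L},T]$ with
$$t\|\nabla v(t)\|^2\le CM/L=CM^{1/4}.$$
At this time, (3.1) with $K=M^{7/12}$ yields $\|v(t)\|\le CM^{5/12}$. We apply (2.6) once more, between $t$ and $T$:
$$
M=1+\|v(T)\|^2\le C\big(M^{5/6}+1+M^{3/4}\big).
$$
In both cases $M$ is bounded independently of $T$. ∎

### 3.2. Rescaling and convergence

Given $T_n\to\infty$ and $a_n>0$, define
$$
z_n(t,x)=a_n^{-1}\sqrt{T_n}\;v\big(T_nt,\sqrt{T_n}\,x\big)\quad\text{for }T_n^{-1}\le t\le1,\tag{3.2}
$$
and $z_n=0$ for $t<T_n^{-1}$. Suppose that, for some $\mu\in[0,1/2)$ and all $\theta>0$,
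$$
\|z_n(t)\|^2+\int_{t/2}^t\|\nabla z_n\|^2\le Ct^{-2\mu},\qquad a_n\ge T_n^{-\mu},\qquad a_n^{-1}\|e^{\theta T_n\Delta}v_0\|\to0.\tag{3.3}
$$
Then $\int_0^1\|\nabla z_n\|$ is bounded. After rescaling, the remainder in (2.8) is therefore at most $\theta^{-1/2}(C\delta+C_{\delta,\varepsilon}T_n^{\varepsilon+\mu-1/2})$. Choose $\varepsilon<1/2-\mu$, and let $n\to\infty$ and then $\delta\to0$. For each $\theta>0$, we get
$$
e^{\theta\Delta}z_n(t)=e^{\theta\Delta}\mathcal Kz_n(t)-a_n\int_0^t\mathcal N(t-s+\theta)(z_n\otimes z_n)\,ds+o(1)\tag{3.4}
$$
in $L^2$, uniformly in $t\in(0,1]$. Moreover, for $0<t_1<1$,
$$
\int_{t_1}^1\|z_n-e^{\theta\Delta}z_n\|^2\,dt\le C_{t_1}\theta.\tag{3.5}
$$

First take $a_n=1$ and $\mu=0$. Condition (3.3) holds by Proposition 3.1 and (2.7). For fixed $\theta$, the right-hand side of (3.4), without the $o(1)$, is bounded in $L^\infty(0,1;H^1)\cap H^1(0,1;L^2)$. It is thus relatively compact in $C([0,1];L^2_{loc})$. Together with (3.5), this shows that a subsequence of $z_n$ converges in $L^2_{loc}((0,1]\times\mathbb R^2)$ to some
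$$z\in L^\infty(0,1;L^2)\cap L^2_{loc}((0,1];H^1).$$

Test (3.4) with a divergence-free $\varphi\in C_c^\infty$. The uniform $L^2$ bound controls the contributions of small $s$ and large $|x|$, so we may let $n\to\infty$. We then let $\theta\to0$. The limit satisfies the equation of Lemma 2.4, and so $z=0$.

The sequence $T_n$ was arbitrary, and $(t+|x|^2)^{-1}$ vanishes at spatial infinity. Hence, for every $\Lambda>1$,
$$
\int_{T/\Lambda}^T\int_{\mathbb R^2}\frac{|v|^2}{t+|x|^2}\,dx\,dt\longrightarrow0\qquad\text{as }T\to\infty.
$$
Integrating (2.4) with $\tau=0$, we deduce
$$
\|v(T)\|^2+\int_s^T\|\nabla v\|^2\le C\|v(s)\|^2+o(1)\qquad\text{uniformly in }s\in[T/\Lambda,T],\tag{3.6}
$$
with $C$ independent of $\Lambda$. In particular, for large $T$ there is $s\in[T/\Lambda,T]$ with $s\|\nabla v(s)\|^2\le C/\log\Lambda$. Apply (3.1) at this time, with $M$ now bounded, and then apply (3.6). This gives
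$$
\limsup_{T\to\infty}\|v(T)\|\le C\Big(K^{-1/2}+\sqrt{K/\log\Lambda}\Big).
$$
Letting $\Lambda\to\infty$ and then $K\to\infty$ proves that $\|v(t)\|\to0$.

### 3.3. Decay rates

Let $0<\mu<1/2$ and $\|e^{t\Delta}v_0\|=O(t^{-\mu})$. Suppose that $t^\mu\|v(t)\|$ is unbounded. Choose $T_n\to\infty$ such that
$$
A_n:=T_n^\mu\|v(T_n)\|=\max_{1\le t\le T_n}t^\mu\|v(t)\|\longrightarrow\infty,
$$
and take $a_n=\|v(T_n)\|$ in (3.2). Then $\|z_n(t)\|\le t^{-\mu}$ and $\|z_n(1)\|=1$. Condition (3.3) follows from (2.7), since $s^{-1}\le s^{-2\mu}$ for $s\ge1$.

By Section 3.2, $a_n\to0$. The quadratic term in (3.4) is at most $Ca_n\theta^{-1}\int_0^1s^{-2\mu}ds$, so it tends to zero. Lemma 2.5 and (3.4) then give $e^{\theta\Delta}z_n(t)\to0$ in $L^2$ for all $\theta$ and $t$. By dominated convergence and (3.5), $\int_{1/2}^1\|z_n\|^2\to0$. But (2.7) implies
$$
1=\|z_n(1)\|^2\le C\inf_{[1/2,1]}\|z_n\|^2+CA_n^{-2}T_n^{2\mu-1}\longrightarrow0,
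$$
which is a contradiction.

Conversely, assume $\|v(t)\|=O(t^{-\mu})$. Then $\int_1^t\|\nabla v\|=O(t^{1/2-\mu})$ by (2.7). In (2.8) with $\theta=t$, the left-hand side, the integral and the remainder are all $O(t^{-\mu})$ in $L^2$. Hence so is $e^{(2t-1)\Delta}v_0$. This completes the proof of Theorem 1.2. ∎

## 4. Pointwise decay and motion of the disk

### 4.1. Proof of Theorem 1.1

We work in the frame translating with the disk. Let $\mathcal L^a$ be the space of divergence-free fields in $L^a(\mathbb R^2)$ that are rigid on the unit disk. Let $\mathbb P$ be the projector onto $\mathcal L^2$ that is orthogonal for the kinetic energy. Let $A$ be the fluid-structure operator, which generates the linearization of (1.1)–(1.3) at rest; see [FH, Section 2].

The projector $\mathbb P$ is bounded on $L^a$ for $1<a<\infty$ [WX]. By [EHL, Theorem 1.1],
$$
\|\nabla e^{-tA}\mathbb Pf\|+\|e^{-tA}\mathbb Pf\|_\infty\le C_at^{-1/a}\|f\|_a\qquad(1<a\le2,\ t>0).\tag{4.1}
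$$
For an obstacle, $A$ and $\mathbb P$ denote the Stokes operator and the Leray projector, and (4.1) is proved in [DS].

**Lemma 4.1.** *Let $W$ be a strong solution of $\partial_tW+AW=-\mathbb P(f_1+f_2+f_3)$ for large times, with $\|W(t)\|\to0$. Set $y=\|\nabla W\|+|\ell_W|$, where $\ell_W$ is the translation velocity of $W$. Assume that, for some $a\in(1,2]$ and $\nu>0$,*
$$
\|f_1\|_{4/3}\le C\|W\|^{1/2}y^{3/2},\qquad\|f_2\|\le C\big(t^{-1/2}y+y^2+t^{-1}\|W\|\big),\qquad\|f_3\|_a\le Ct^{\frac1a-\frac32-\nu}.
$$
*Then, for large $t$,*
$$
\|\nabla W(t)\|+\|W(t)\|_\infty\le Ct^{-1/2}\Big(\sup_{s\ge t/2}\|W(s)\|+t^{-\nu}\Big).
$$

*Proof.* Let $\kappa\in(0,1)$, let $T$ be large, and put $\epsilon=\sup_{s\ge T}\|W(s)\|+T^{-\nu}$. For $T\le t\le(1+\kappa)T$, define
$$Y(t)=\sup_{T\le s\le t}(s-T)^{1/2}y(s).$$
On $[(T+t)/2,t]$ we have $y\le C(t-T)^{-1/2}Y(t)$. Duhamel's formula on this interval and (4.1) give
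$$
(t-T)^{1/2}\big(\|\nabla W(t)\|+\|W(t)\|_\infty\big)\le C\big(\epsilon+\epsilon^{1/2}Y^{3/2}+Y^2+\sqrt\kappa\,Y\big)(t),\tag{4.2}
$$
with $C$ independent of $\kappa$ and $T$. Since $|\ell_W|\le\|W\|_\infty$ and $Y$ is nondecreasing, the right-hand side also bounds $Y(t)$.

Fix $\kappa$ with $C\sqrt\kappa\le1/2$. The function $Y$ is continuous and $Y(T)=0$. For $\epsilon$ small, a continuity argument therefore gives $Y\le4C\epsilon$. Now take $t=(1+\kappa)T$ in (4.2). ∎

We apply the lemma to $W(t,x)=w^0(t,x+h(t))$, for which $\|W\|\to0$ by Theorem 1.2. In (2.5), absorb $\alpha^2\Pi$ into the pressure. This produces a force $O(t^{-3/2})$ on the disk and no torque. The equation then has the required form, with
$$
f_1=\mathbf 1_{\mathcal F}\,W\cdot\nabla W,\qquad f_2=\mathbf 1_{\mathcal F}\big((U-\ell)\cdot\nabla W+\alpha W\cdot\nabla\Theta\big),
$$
where $U$, $\Theta$ and $\mathcal F$ are translated as well. The term $f_3$ collects $\Delta c-r$ in the fluid, and $\ell_U'$ and the above force on the disk.

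The bound on $f_1$ is Ladyzhenskaya's inequality. The bound on $f_2$ follows from $|U-\ell|\le Ct^{-1/2}+|\ell_W|$. The term $f_3$ is supported in $B(0,2)$ and satisfies $\|f_3\|\le C/t$, so any $\nu=1/a-1/2\in(0,1/2)$ is allowed.

If $v_0\in L^q$, then $\|e^{t\Delta}v_0\|=O(t^{1/2-1/q})$. Theorem 1.2 and Lemma 4.1 thus show that
$$
\|v\|_\infty+\|\nabla v\|+|\omega|+|\ell_W|
$$
is $o(t^{-1/2})$ in general, and $O(t^{-1/q})$ when $v_0\in L^q$.

Finally, $h'=\alpha\Theta(t,h)+\ell_W$ and $h\cdot\Theta(t,h)=0$, so that $\frac d{dt}|h|\le|\ell_W|$. Hence $|h|=o(t^{1/2})$ in general, and $|h|=O(t^{1-1/q})$ when $v_0\in L^q$. The bound on $\ell$ follows from $|\Theta(t,h)|\le C|h|/t$. Centering the vortex at $h$ changes it by $O(|h|t^{1/p-1})$ in $L^p$, and changes its gradient by $O(|h|/t)$ in $L^2$. This proves Theorem 1.1. ∎

### 4.2. Proof of Theorem 1.3

Let $\mu=1/2+\gamma<3/4$. We write $O(t^{a+})$ for a quantity that is $O(t^{a+\varepsilon})$ for every $\varepsilon>0$. Since $v_0\in L^q$ for all $q\in(1,2)$, Theorem 1.1 gives
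$$
\|v\|=O(t^{-\frac12+}),\qquad |h|=O(t^{0+}),\qquad |\ell|+\|\nabla v\|+\|u\|_{H^1(B)}=O(t^{-1+}).\tag{4.3}
$$

*Step 1. A sharper Duhamel formula.* We repeat the proof of Lemma 2.3 with $\theta=1$ and $k=c[\phi]$. The test function $\phi-k$ now equals $\phi(s,h)$ near the disk. By (1.3), the right-hand side of (2.10) gains the term $-(m-\pi)\int_1^t\ell'\cdot\phi(s,h)\,ds$. Integrated by parts, this term equals
$$
(m-\pi)\Big(\int E_{\ell(1)}(t)\cdot\varphi-\ell(t)\cdot\phi(t,h(t))+\int_1^t\ell\cdot\frac d{ds}\phi(s,h)\,ds\Big).
$$
Here we used $\ell(1)\cdot\phi(1,0)=\int E_{\ell(1)}(t)\cdot\varphi$. Let $b=\|u\|_{L^2(B)}$ and $d=t-s+1$. By (2.3) and (4.3),
$$
\|\mathcal R(t,1)-(m-\pi)E_{\ell(1)}(t)\|\le C\Big(b(t)+\frac1t+\int_1^t\Big(\frac{b}{d^{3/2}}+\frac{b^2+\|\nabla u\|_{L^2(B)}}{d}\Big)ds\Big)=O(t^{-1+}).
$$
By (4.3) again, $v-e^\Delta v$ and the contribution of $v\otimes v$ to (2.8) are $O(t^{-1+})$ in $L^2$.

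The field $v_0-E_{P_0}(1)$ is integrable and divergence-free, so it has mean zero. Its moment of order $\beta$ is finite, and therefore
$$\|e^{t\Delta}v_0-E_{P_0}(t)\|=O(t^{-(1+\beta)/2}).$$
Differentiating $\Theta\cdot\nabla\Theta=-\nabla\Pi$ shows that $\Theta\cdot\nabla E_P+E_P\cdot\nabla\Theta$ is a gradient. Set $z=v-E_P$ for $t\ge1$ and $z=0$ for $t<1$. Formula (2.8) becomes
$$
\|z(t)-e^\Delta\mathcal Kz(t)\|\le Ct^{-\mu}.\tag{4.4}
$$

*Step 2. The bound $\|z(t)\|=O(t^{-\mu})$.* Suppose that this bound fails. Define $T_n$, $A_n$, $a_n$ and $z_n$ as in Section 3.3, with $z$ in place of $v$. Then $\|z_n(t)\|\le t^{-\mu}$, $\|z_n(1)\|=1$, and (4.4) gives
$$
\|z_n(t)-e^{\Delta/T_n}\mathcal Kz_n(t)\|\le CA_n^{-1}t^{-\mu}.
$$
We have $\|\mathcal Kz_n(t)\|\le Ct^{-\mu}$ by (2.1). The operator $e^{\theta\Delta}(e^{\Delta/T_n}-1)$ has norm at most $1/(\theta T_n)$ on $L^2$. Hence Lemma 2.5 applies and gives $\mathcal Kz_n(1)\to0$, which contradicts $\|z_n(1)\|=1$.

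*Step 3. Pointwise bounds.* The field $\bar u=\alpha\Theta+E_P$ satisfies
$$\partial_t\bar u=\Delta\bar u,\qquad \bar u\cdot\nabla\bar u=-\nabla\bar\Pi+E_P\cdot\nabla E_P$$
for some function $\bar\Pi$. Write
$$
\bar u(t,x)=\frac{\alpha x^\perp+P}{8\pi t}+g(t,x).
$$
Since $\Theta(1,\cdot)$ is smooth and odd, Taylor's formula and (4.3) show that $g,\nabla g,\nabla^2g,\partial_tg$ and $\nabla\bar\Pi$ are $O(t^{-2+})$ on $B$.

Let $\bar c=k_\chi[g]$, $\bar U=\bar u-\bar c$ and $\bar w=u-\bar U$. Near the disk, $\bar U$ is the rigid field $(\alpha x^\perp+P)/8\pi t$. The time derivatives of its translation and angular velocities are $O(t^{-2+})$. In the fluid,
$$
(\partial_t+u\cdot\nabla-\Delta)\bar w+\nabla(p-\bar\Pi)=-\bar w\cdot\nabla\bar u-E_P\cdot\nabla E_P+(\partial_t+u\cdot\nabla-\Delta)\bar c+\bar c\cdot\nabla\bar u .
$$
By (2.2), all terms on the right except the first are $O(t^{-2+})$ in $L^2$.

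Thus $\bar w(t,\cdot+h)$ satisfies the hypotheses of Lemma 4.1 with $a=2$ and $\nu=\mu$. Here $f_1$ and $f_2$ are as in Section 4.1, with $\bar U,\bar u$ in place of $U,\alpha\Theta$. Step 2 gives $\|\bar w\|=O(t^{-\mu})$, and therefore
$$
\|\nabla\bar w\|+\|\bar w\|_\infty=O(t^{-1-\gamma}).
$$
This proves the expansions of $u$ and $\omega$, and also
$$
h'=\frac{\alpha h^\perp+P}{8\pi t}+O(t^{-1-\gamma}).
$$
If $\alpha=0$, we integrate this equation directly. If $\alpha\ne0$, it says that $\operatorname{Rot}(-\alpha\log t/8\pi)(h-P^\perp/\alpha)$ has derivative $O(t^{-1-\gamma})$. The formula for $h$ follows in both cases. ∎

## Appendix. Proof of the uniqueness lemmas

We use two results of Gallay and Wayne [GW], valid for every $\alpha\in\mathbb R$.

**(A)** ([GGL, Theorem 1.1]) Let $\Omega\in C((0,T);L^1\cap L^\infty)$ be a solution of the Navier–Stokes vorticity equation in $\mathbb R^2$. If $\Omega$ is bounded in $L^1$ and $\Omega(t)\rightharpoonup\alpha\delta_0$ as $t\to0$, then $\Omega=\alpha G$.

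**(B)** ([GM2, Proposition 2.4]) Consider the vorticity equation linearized at $\alpha G$, in the variables $\xi=x/\sqrt t$, $\tau=\log t$, for the unknown $t\zeta$, where $\zeta$ is the vorticity perturbation. On the subspace of $L^2((1+|\xi|^2)^4d\xi)$ of functions with vanishing moments of order $0$ and $1$, its semigroup has norm at most $Ce^{-\tau}$.

*Proof of Lemma 2.4.* The field $\alpha\Theta+z$ solves the Navier–Stokes equations for $t>0$. The usual two-dimensional smoothing estimates and scaling give $\|\nabla^jz(t)\|\le C_jt^{-j/2}$. By (2.1),
$$
\|z(t)\|_{4/3}\le C\int_0^t\big((t-s)^{-3/4}+(t-s)^{-1/2}s^{-1/4}\big)ds\le Ct^{1/4}.
$$
By interpolation,
$$\|\nabla z\|_{8/5}\le C\|z\|_{4/3}^{1/2}\|\nabla^2z\|^{1/2}\le Ct^{-3/8}.$$
Since $\|\Theta\|_4\le Ct^{-1/4}$, $\|\Theta\|_{8/3}\le Ct^{-1/8}$ and $\|\nabla\Theta\|\le Ct^{-1/2}$, we get
$$\|F[z]\|_1\le C,\qquad \|\nabla F[z]\|_1\le Ct^{-1/2}.$$
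The vorticity $\zeta=\operatorname{curl}z=-\int_0^te^{(t-s)\Delta}\operatorname{curl}\operatorname{div}F[z]\,ds$ therefore satisfies
$$
\|\zeta(t)\|_1\le C\int_0^{t/2}\frac{ds}{t-s}+C\int_{t/2}^t\frac{ds}{\sqrt{(t-s)s}}\le C.
$$
The same bounds show that $\zeta\in C((0,1);L^1\cap L^\infty)$.

As $t\to0$, we have $z(t)\to0$ in $L^{4/3}$. Thus $\zeta(t)\to0$ in distributions, and hence weakly as measures. The velocity $\alpha\Theta+z\in L^4$ is given by the Biot–Savart law, so (A) applies to $\alpha G+\zeta$. We conclude that $\zeta=0$, and so $z=0$. ∎

*Proof of Lemma 2.5.* *Step 1. Reduction to $z=\mathcal Kz$.* From any subsequence, extract a further one such that $t^\mu z_n\rightharpoonup t^\mu z$ weakly-$*$ in $L^\infty(0,1;L^2)$. We claim that $\mathcal Kz_n(t)\to\mathcal Kz(t)$ strongly for each $t$.

The integrand defining $\mathcal Kz_n(t)$ is bounded in $L^2$ by $C(t-s)^{-3/4}s^{-1/4-\mu}$. Up to a uniformly small error, we may therefore restrict $s$ to a compact subinterval of $(0,t)$. Since $\Theta(s)\in L^4$, we may also truncate $\Theta$ to a large ball. The remaining operator is Hilbert–Schmidt, which proves the claim.

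The hypothesis now gives $z=\mathcal Kz$, with $\|z(t)\|\le t^{-\mu}$. It suffices to show that $z=0$.

*Step 2. Localization of the vorticity.* Let $\zeta=\operatorname{curl}z$. Linear parabolic smoothing and scaling give $\|\zeta(t)\|\le Ct^{-1/2-\mu}$. Hence the function
$$
\Phi(R)=\sup_{0<t\le1}t^{1/2+\mu}\|\zeta(t)\|_{L^2(|x|>R\sqrt t)}
$$
is bounded. We have
$$
\zeta(t)=-\alpha\int_0^te^{(t-s)\Delta}\operatorname{div}j\,ds,\qquad j=\Theta\zeta+Gz.
$$
The identity $j^\perp=\operatorname{div}(\Theta\otimes z+z\otimes\Theta)-\nabla(\Theta\cdot z)$ shows that $j=\operatorname{div}f$ with $|f|\le C|\Theta||z|$. In particular, $\int_0^1\|f\|_{4/3}\,ds<\infty$.

For $R\ge1$, we estimate $\zeta(1)$ on $\{|x|>2R\}$. Other times are handled by the scaling $z\mapsto\lambda^{1+2\mu}z(\lambda^2t,\lambda x)$, $\lambda\le1$, which preserves the hypotheses and does not increase $\Phi$. Let $\eta_R$ be a smooth cut-off that vanishes for $|x|\le R$ and equals $1$ for $|x|\ge3R/2$.

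The part $(1-\eta_R)j$ is supported at distance at least $R/2$ from $\{|x|>2R\}$. After integration by parts, it contributes at most $Ce^{-c_0R^2}\int_0^1\|f\|_{4/3}\,ds$, for some $c_0>0$.

For the other part, $|\Theta|\le C/R$ on the support of $\eta_R$, so
$$
\|e^{(1-s)\Delta}\operatorname{div}(\eta_Rj)\|\le C(1-s)^{-1/2}\Big(R^{-1}s^{-1/2-\mu}\,\Phi(R/\sqrt s)+e^{-c_0R^2}s^{-\mu}\Big).
$$
For $s\le1/2$, writing $j=\operatorname{div}f$ gives the alternative bound $CR^{-1}s^{-\mu}$. Using the latter for $s\le1/2$ and the former for $s>1/2$, we first get $\Phi(R)\le C/R$. Using the former for all $s$, we get
$$
\Phi(2R)\le Ce^{-c_0R^2}+\frac CR\int_0^1(1-s)^{-1/2}s^{-1/2-\mu}\,\Phi(R/\sqrt s)\,ds.
$$
By induction, $\Phi(R)\le C_NR^{-N}$ for every $N\ge1$.

*Step 3. Conclusion.* By Step 2, the Fourier transform $\widehat\zeta(t,\cdot)$ is smooth. The Duhamel formula and the Hausdorff–Young inequality give $|\xi|^{-2}\widehat\zeta(t,\xi)\in L^4$. This forces $\widehat\zeta$ and its gradient to vanish at $\xi=0$.

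Thus $Z(\tau,\xi)=e^\tau\zeta(e^\tau,e^{\tau/2}\xi)$ belongs to the subspace in (B), with norm at most $Ce^{-\mu\tau}$ for $\tau\le0$. Since $Z$ solves the linearized equation, (B) bounds the norm of $Z(\tau)$ by $Ce^{-(\tau-\tau')}e^{-\mu\tau'}$ for every $\tau'<\tau$. Letting $\tau'\to-\infty$ gives $Z=0$, and hence $z=0$. ∎

## References

[DS] W. Dan, Y. Shibata, On the $L_q$–$L_r$ estimates of the Stokes semigroup in a two-dimensional exterior domain, *J. Math. Soc. Japan* 51 (1999); and Remark on the $L_q$–$L_\infty$ estimate of the Stokes semigroup in a 2-dimensional exterior domain, *Pacific J. Math.* 189 (1999).

[EHL] S. Ervedoza, M. Hillairet, C. Lacave, Long-time behavior for the two-dimensional motion of a disk in a viscous fluid, *Comm. Math. Phys.* 329 (2014).

[FH] G. Ferriere, M. Hillairet, Unbounded-energy solutions to the fluid+disk system and long-time behavior for large initial data, *C. R. Math.* 361 (2023), 453–485.

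[FRZ] E. Feireisl, A. Roy, A. Zarnescu, On the motion of a small rigid body in a viscous compressible fluid, *Comm. Partial Differential Equations* 48 (2023).

[GGL] I. Gallagher, Th. Gallay, P.-L. Lions, On the uniqueness of the solution of the two-dimensional Navier–Stokes equation with a Dirac mass as initial vorticity, *Math. Nachr.* 278 (2005).

[GM1] Th. Gallay, Y. Maekawa, Long-time asymptotics for two-dimensional exterior flows with small circulation at infinity, *Anal. PDE* 6 (2013), 973–991.

[GM2] Th. Gallay, Y. Maekawa, Existence and stability of viscous vortices, in *Handbook of Mathematical Analysis in Mechanics of Viscous Fluids*, Springer; arXiv:1610.08384.

[GW] Th. Gallay, C. E. Wayne, Global stability of vortex solutions of the two-dimensional Navier–Stokes equation, *Comm. Math. Phys.* 255 (2005).

[IKL] D. Iftimie, G. Karch, C. Lacave, Self-similar asymptotics of solutions to the Navier–Stokes system in two dimensional exterior domain, arXiv:1107.2054.

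[ILN] D. Iftimie, M. C. Lopes Filho, H. J. Nussenzveig Lopes, Two-dimensional incompressible viscous flow around a small obstacle, *Math. Ann.* 336 (2006).

[LT] C. Lacave, T. Takahashi, Small moving rigid body into a viscous incompressible fluid, *Arch. Ration. Mech. Anal.* 223 (2017).

[M] Y. Maekawa, On asymptotic stability of global solutions in the weak $L^2$ space for the two-dimensional Navier–Stokes equations, *Analysis* 35 (2015).

[S] M. E. Schonbek, $L^2$ decay for weak solutions of the Navier–Stokes equations, *Arch. Rational Mech. Anal.* 88 (1985).

[TT] T. Takahashi, M. Tucsnak, Global strong solutions for the two-dimensional motion of an infinite cylinder in a viscous fluid, *J. Math. Fluid Mech.* 6 (2004), 53–77.

[W] M. Wiegner, Decay results for weak solutions of the Navier–Stokes equations on $\mathbb R^n$, *J. London Math. Soc.* 35 (1987).

[WX] Y. Wang, Z. Xin, Analyticity of the semigroup associated with the fluid-rigid body problem and local existence of strong solutions, *J. Funct. Anal.* 261 (2011).
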